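\documentclass[reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[margin=1.25in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Observable sets on $\R\times\T$]
{The measurable sets that observe the Schr\"odinger equation on the cylinder $\R\times\T$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Observability from measurable sets on $\R\times\T$}

Let $\T=\R/2\pi\Z$. Call a measurable set $E\subset\R\times\T$ \emph{observable in time $T$} if
$\|f\|_{L^2}^2\le C_T\int_0^T\|e^{it\Delta}f\|_{L^2(E)}^2\,dt$ for some $C_T$ and all $f\in L^2(\R\times\T)$. Call it \emph{$(\gamma,L)$-thick} if
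\begin{equation*}
|E\cap([a,a+L]\times\T)|\ge 2\pi\gamma L\qquad\text{for all }a\in\R,
\end{equation*}
and \emph{thick} if this holds for some $\gamma,L>0$. Our main result is that the two notions coincide.

\begin{theorem}\label{Main}
A measurable set $E\subset\R\times\T$ is observable in some time if and only if it is thick, and it is then observable in every time. More precisely, there is $C=C(\gamma,L)$ such that for every $(\gamma,L)$-thick set $E$, every $T>0$ and every $f\in L^2(\R\times\T)$,
\begin{equation}\label{Obs}
\|f\|_{L^2(\R\times\T)}^2\le Ce^{C/T}\int_0^T\|e^{it\Delta}f\|_{L^2(E)}^2\,dt.
\end{equation}
\end{theorem}

There is no loss of derivatives in \eqref{Obs}. The set $E$ may have empty interior, may oscillate on finer and finer scales as $|x|\to\infty$, and may miss open families of closed geodesics.

Two families of Gaussians show that the statement is sharp. $(i)$ For $f=e^{-(x-a)^2/4}$ and $0\le t\le T$ we have $|e^{it\Delta}f|^2\le e^{-(x-a)^2/(2+2T^2)}$. If $E$ is observable, the integral of the last function over $E$ is bounded below uniformly in $a$. The region $|x-a|>L/2$ contributes little when $L$ is large, so $E$ is thick. This proves the necessity in Theorem \ref{Main}. $(ii)$ The evolution of $e^{-|z-z_0|^2/4T}$ in $\R^2$ is bounded by $e^{-|z-z_0|^2/8T}$ for $0\le t\le T$. Periodizing in $y$, we see that the constant in \eqref{Obs} is at least $e^{c/T}$ for small $T$ whenever $E$ misses a disc around $z_0$ (compare \cite{Mi1}).

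We prove \eqref{Obs}, uniformly in $\alpha\in\R$, for functions with $f(x,y+2\pi)=e^{2\pi i\alpha}f(x,y)$. This gives two more geometries. A subset of the plane is called thick if it fills a fixed proportion of every square of some fixed side, and a subset of a strip is called thick if it is so as a subset of the cylinder.

\begin{corollary}\label{Cor}
The characterization of Theorem \ref{Main}, with a constant of the form $Ce^{C/T}$, also holds
\begin{enumerate}
\item[(a)] for all measurable subsets of $\R\times(0,\pi)$, with Dirichlet or Neumann conditions;
\item[(b)] in $\R^2$, for all measurable sets invariant under one nonzero translation.
\end{enumerate}
\end{corollary}

Part (a) follows by odd or even reflection. In (b) we rotate and dilate so that the translation is $(0,2\pi)$, apply \eqref{Obs} to $\sum_{n}e^{-2\pi in\alpha}f(x,y+2\pi n)$, and integrate over $\alpha\in[0,1]$. Necessity follows as in $(i)$, with an extra factor $\sin y$ in the Dirichlet case and a Gaussian in $y$ in the plane.

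On the line, the observable sets were identified as the thick sets by Huang--Wang--Wang \cite{HWW} and Martin--Pravda-Starov \cite{MPS}, and arbitrarily short times were reached by Su--Sun--Yuan \cite{SSY}. In higher dimensions thickness is still necessary, and its sufficiency was raised as an open problem in \cite{MPS}; see also \cite{GK,LBM}. For the heat equation on a strip the answer is positive \cite{Eg}. For the Schr\"odinger equation the known sufficient conditions ask for more. They cover sets of positive measure in $\T^2$ \cite{BZ} (see also \cite{BuZh}), fully periodic open sets \cite{Ta,Wu}, doubly periodic measurable sets in $\R^2$ \cite{LBM}, and sets that are thick on scales shrinking at infinity \cite{LBY}. Green and Kleinhenz \cite{GK} treat uniformly continuous weights under a dynamical hypothesis, the comb geometric control condition. Theorem \ref{Main} and Corollary \ref{Cor} settle the problem on the cylinder and on the strip, and, for the free equation, remove one of the two periods required in \cite{LBM}. The thick set exhibited in the introduction of \cite{GK} as violating the comb condition has a period, so it is observable.

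One step of our argument draws on the proof by Barron, Christ and Pausader \cite{BCP} of the global endpoint Strichartz estimate on $\R\times\T$, which builds on \cite{TaTz}. Under a Gaussian window, they write a quartic integral in frequency space as a form with kernel $e^{-Q^2/4}\delta(k_1-k_2+k_3-k_4)$. They sum the kernel without loss by cutting a thin annulus of $\R\times\Z$ into a few nearly tangent lines and dyadic blocks of transversal ones. We use the same expansion, and a similar decomposition, to get a \emph{lower} bound. The expansion shows that the densities of nearly orthogonal waves are nearly uncorrelated, so that many such waves cannot all be small on one set. To produce many small waves from a single one we use the classical two-constants inequality for bounded analytic functions \cite{HJ}. The use of $L^4$ bounds for uniqueness on measurable sets goes back to Zygmund \cite{Zy}, and Nazarov \cite{Na} obtained constants depending only on the measure for lacunary series. Analytic extension in time is used for unique continuation in \cite{BuZh}, and the reduction of observability to spectral windows is standard \cite{Mi2}.

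Since neither \eqref{Obs} nor the Strichartz estimate of \cite{BCP,TaTz} loses derivatives, the two can be combined for the mass-critical equation
\begin{equation*}
i\partial_tu+\Delta u=\pm|u|^2u+\one_EF\qquad\text{on }\R\times\T.
\end{equation*}
If $E$ is thick, $T>0$, and $u_0,u_1$ are small enough in $L^2$, then some $F\in C([0,T];L^2)$ steers $u_0$ to $u_1$ in time $T$. Indeed, $G=\int_0^Te^{-it\Delta}\one_Ee^{it\Delta}dt$ is invertible by \eqref{Obs}. By the Strichartz estimate, duality and \cite{CK}, the operator $\mathcal DF=-i\int_0^te^{i(t-s)\Delta}F(s)ds$ maps $L^{4/3}_{t,x,y}+L^1_tL^2$ to $X=C_tL^2\cap L^4_{t,x,y}$. Therefore
\begin{equation*}
u\mapsto e^{it\Delta}u_0+\mathcal D\big(\pm|u|^2u+\one_Ee^{it\Delta}\varphi_u\big),\qquad
iG\varphi_u=u_0+e^{-iT\Delta}\big(\mathcal D(\pm|u|^2u)(T)-u_1\big),
\end{equation*}
is a contraction on a small ball of $X$, and its fixed point equals $u_1$ at time $T$.

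We do not answer the following questions.
\begin{enumerate}
\item Is every measurable thick subset of $\R^2$ observable? Our proof needs the period, because it makes the spectrum discrete in one variable.
\item Does Theorem \ref{Main} hold on $\R\times\T^n$ for $n\ge2$? The quartic form then has nontrivial resonances.
\item Does it hold for $-\Delta+V$ with $V$ bounded and not periodic in $x$?
\end{enumerate}

\section{Proof of Theorem \ref{Main}}

Let $\Lambda=\Z+\alpha$. We write $z=(x,y)$, $\zeta=(\xi,k)$ and
\begin{equation*}
f(x,y)=\sum_{k\in\Lambda}f_k(x)e^{iky},\qquad f_k(x)=\int_\R\widehat f(\xi,k)e^{ix\xi}d\xi.
\end{equation*}
The spectrum of $f$ is the support of $\widehat f$ in $\R\times\Lambda$, and $m(D)$ is the multiplier with symbol $m$. The function $|f|$ lives on $\R\times\T$, and we abbreviate $\|f\|=\|f\|_{L^2(\R\times\T)}$ and $\|f\|_E=\|f\|_{L^2(E)}$. We may assume that $E$ is a Borel set. Constants, explicit or implicit, depend only on $\gamma$ and $L$.

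It suffices to prove \eqref{Obs} for $T\le1$ and $\|f\|=1$, with the time interval $[-T/2,T/2]$. For $s>0$ and $\tau\in\R$ let
\begin{equation*}
F_\tau=\frac1{s\sqrt{2\pi}}\int_\R e^{-t^2/2s^2}e^{it\tau}e^{it\Delta}f\,dt=e^{-s^2(\tau+\Delta)^2/2}f,
\end{equation*}
and let $F_\tau'$ be the part of $F_\tau$ with spectrum in $\{||\zeta|^2-\tau|>W\}$. Plancherel's theorem gives
\begin{equation}\label{Planch}
\begin{gathered}
\int\|F_\tau\|^2d\tau=\frac{\sqrt\pi}{s},\qquad \int\|F'_\tau\|^2d\tau\le\frac{\sqrt\pi}{s}e^{-s^2W^2},\\
\int\|F_\tau\|_E^2\,d\tau\le\frac1{s^2}\int_{-T/2}^{T/2}\|e^{it\Delta}f\|_E^2\,dt+\frac{\sqrt\pi}{s}e^{-T^2/4s^2}.
\end{gathered}
\end{equation}
The spectrum of $F_\tau-F'_\tau$ lies in an annulus. With the notation
\begin{equation*}
\A(\lambda,W)=\{\zeta\in\R\times\Lambda:\ 0\le\lambda^2-|\zeta|^2\le W\},
\end{equation*}
everything reduces to the following uncertainty principle, which is uniform in the radius.

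\begin{lemma}\label{Cluster}
If $E$ is $(\gamma,L)$-thick, $\lambda>0$, $W\ge1$, and $f$ has spectrum in $\A(\lambda,W)$, then
\begin{equation*}
\|f\|\le e^{C\sqrt W}\|f\|_E.
\end{equation*}
\end{lemma}

Indeed, the lemma gives $\|F_\tau\|\le e^{C_0\sqrt W}(\|F_\tau\|_E+2\|F'_\tau\|)$. We square, integrate in $\tau$, and use \eqref{Planch} with $s^2=T/2W$ to get
\begin{equation*}
1\le e^{2C_0\sqrt W}\Big(\frac{2}{s\sqrt\pi}\int_{-T/2}^{T/2}\|e^{it\Delta}f\|_E^2\,dt+10e^{-TW/2}\Big).
\end{equation*}
If $W=A/T^2$ with $A$ large in terms of $C_0$, the last term contributes at most $1/2$, and \eqref{Obs} follows.

To prove Lemma \ref{Cluster} we need some notation. For $|k|\le\lambda$ put $\xi_k=\sqrt{\lambda^2-k^2}$ and $\zeta_k=(\xi_k,k)$. For $\omega\in\R^2$ with $|\omega|=\lambda$, the affine function
\begin{equation}\label{Defq}
q_\omega(\zeta)=\lambda^2-\zeta\cdot\omega=\tfrac12|\zeta-\omega|^2+\tfrac12(\lambda^2-|\zeta|^2)
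\end{equation}
is nonnegative on $\A(\lambda,W)$. For $v\in\R^2$ we define the Poisson average along $v$ and its level sets by
\begin{equation*}
P_vg(z)=\frac1\pi\int_\R g(z-\tau v)\frac{d\tau}{1+\tau^2},\qquad E(v,\theta)=\{P_v\one_E\ge\theta\}.
\end{equation*}
The proof uses Lemmas \ref{Quartic}, \ref{Poisson}, \ref{Line} and \ref{Arc}, which are established afterwards.

\begin{proof}[Proof of Lemma \ref{Cluster}]
Suppose that the lemma fails for some $(\gamma,L)$. Then for each $n\ge1$ there are $\alpha$, $\lambda$, $W\ge1$, a $(\gamma,L)$-thick set $E$ and a function $f$ with spectrum in $\A(\lambda,W)$ such that
\begin{equation}\label{Counter}
\|f\|=1,\qquad\|f\|_E\le e^{-n\sqrt W}.
\end{equation}
We suppress the index $n$ and always take it large. A quantity is called \emph{negligible} if, for every $C$, it is at most $e^{-C\sqrt W}$ for all large $n$. Negligible quantities tend to zero. They remain negligible when raised to a fixed positive power or multiplied by $e^{C\sqrt W}$.

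By Lemma \ref{Arc}, we may change $\alpha,\lambda,W,E$ and find $R>0$ and $h$ with $\|h\|=1$ such that
\begin{equation}\label{Reduced}
\begin{split}
&E\text{ is }(\gamma/4,L)\text{-thick and }\|h\|_E\text{ is negligible};\\
&\text{the spectrum of $h$ lies in }\A(\lambda,W)\cap\{R/3\le\xi\le3R\}\text{ and has diameter at most }2R;\\
&\ell:=R/W\to\infty\quad\text{and}\quad\ell\sum_k|h_k(0)|^2\gtrsim1.
\end{split}
\end{equation}
Let $\Gamma$ be the finite set of $k$ with $h_k\ne0$. On the spectrum of $h$ we have $0\le\xi_k^2-\xi^2\le W$, so
\begin{equation}\label{Short}
0\le\xi_k-\xi\le2/\ell,\qquad R/3\le\xi_k\le4R.
\end{equation}
Moreover,
\begin{equation}\label{Hull}
\sqrt{\lambda^2-\kappa^2}\le6R\quad\text{for all $\kappa$ in the convex hull of $\Gamma$}.
\end{equation}
This follows from monotonicity if the hull does not contain $0$. If it does, then $|k|\le2R$ on $\Gamma$ and $\lambda\le\xi_k+|k|\le6R$.

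Put $c_k=\sqrt\ell\,h_k(0)$. By \eqref{Short} and Cauchy--Schwarz, $|c_k|\lesssim\|h_k\|_{L^2(\R)}$. Hence $\sum|c_k|^2\approx1$, and Lemma \ref{Line} shows that
\begin{equation*}
\beta:=\max_k|c_k|\quad\text{is negligible}.
\end{equation*}
We will choose a large integer $K$ and then a small $\delta\in(0,1)$, both independent of $n$. Implicit constants do not depend on them, while $o(1)$ refers to $n\to\infty$ with $K$ and $\delta$ fixed. Set
\begin{equation}\label{Defmu}
w=\delta\ell,\qquad I=[-w,w]\times\T,\qquad d\mu=\frac{e^{-x^2/w^2}}{2\pi^{3/2}w}\,dxdy.
\end{equation}
Then $\mu$ is a probability measure on $\R\times\T$.

\medskip

We first extract $K$ nearly orthogonal waves from $h$. Place the mass $|c_k|^2$ at the point $\zeta_k$, for each $k\in\Gamma$. For $1\le j\le K$ let $t_j=2^{-j}\sum|c_k|^2$. Let $r_j$ be the least radius of a closed disc which is centered at one of the points $\zeta_k$ and has mass at least $t_j$, and let $\omega_j$ be the center of such a disc. The disc contains at most $2r_j+1$ of the points, so $t_j\le(2r_j+1)\beta^2$. Thus $1/r_j$ is negligible.

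By minimality, every square of side $r_j/2$ has mass less than $t_j$. Tiling the plane by such squares, we find that the weights $m_j(k)=e^{-|\zeta_k-\omega_j|^2/2r_j^2}$ satisfy
\begin{equation*}
\sum_km_j(k)|c_k|^2\lesssim t_j,\qquad M_j:=\sum_km_j(k)^2|c_k|^2\ge t_j/e.
\end{equation*}
The unit vectors $a_j(k)=M_j^{-1/2}m_j(k)c_k$ of $\ell^2(\Gamma)$ therefore obey
\begin{equation*}
|\langle a_i,a_j\rangle|^2\lesssim\frac{\min(t_i,t_j)^2}{t_it_j}=2^{-|i-j|},\qquad\|a_j\|_\infty^2\lesssim2^K\beta^2.
\end{equation*}
Define
\begin{equation*}
u_j(x,y)=\sum_{k\in\Gamma}a_j(k)e^{i(\xi_kx+ky)},\qquad U=\frac1K\sum_{j=1}^K|u_j|^2.
\end{equation*}
Lemma \ref{Quartic} applies because of \eqref{Hull}. Since $R/w=W/\delta$, it gives
\begin{equation}\label{LLN}
\int(U-1)^2d\mu\le\frac{C_1}K+C2^K\delta^{-2}W^2\beta^2=\frac{C_1}K+o(1).
\end{equation}

\medskip

Next we find one set on which all the $u_j$ are small. Let
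\begin{equation*}
H_j=e^{-q_{\omega_j}(D)/r_j^2}h,\qquad v_j=\omega_j/r_j^2,\qquad\theta=\frac{\gamma}{64\pi K},\qquad E^*=E\cap I\cap\bigcap_{j=1}^KE(v_j,\theta).
\end{equation*}
By \eqref{Hardy1}, each $\|H_j\|_{E^*}$ is negligible. The first component of $v_j$ satisfies
\begin{equation}\label{vsmall}
0\le v_{j,1}\le4R/r_j^2=4W\ell/r_j^2\le w.
\end{equation}
Since $w\ge L$ for large $n$, thickness gives $|E\cap I|\ge\pi\gamma w/2$. By \eqref{BadSet} and \eqref{vsmall}, the $K$ intersections remove a set of measure at most $16\pi^2K\theta w=\pi\gamma w/4$. Hence
\begin{equation*}
\mu(E^*)\ge\mu_0:=\frac{\gamma}{8e\sqrt\pi}.
\end{equation*}
We now fix $K\ge8C_1/\mu_0$. For large $n$, \eqref{LLN} and Cauchy--Schwarz give
\begin{equation}\label{Lower}
\int_{E^*}U\,d\mu\ge\mu(E^*)-\mu(E^*)^{1/2}(\mu_0/4)^{1/2}\ge\mu_0/2.
\end{equation}

\medskip

It remains to compare $H_j$ with $u_j$. By \eqref{Defq}, the coefficient of $e^{iky}$ in $H_j$ is
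\begin{equation*}
m_j(k)e^{i\xi_kx}\int\widehat h(\xi,k)e^{(\xi-\xi_k)(ix+v_{j,1})}d\xi.
\end{equation*}
For $|x|\le w$ the exponent inside the integral has modulus at most $4\delta$, by \eqref{Short} and \eqref{vsmall}. So the integral equals $h_k(0)+O(\delta\ell^{-1/2}\|h_k\|_{L^2(\R)})$. Summing squares in $k$, we obtain
\begin{equation*}
\big\|\sqrt\ell\,H_j(x,\cdot)-\sqrt{M_j}\,u_j(x,\cdot)\big\|_{L^2(\T)}\lesssim\delta\qquad\text{for }|x|\le w.
\end{equation*}
The density of $\mu$ is at most $1/\delta\ell$ and $M_j\gtrsim2^{-K}$, so
\begin{equation*}
\int_{E^*}U\,d\mu\lesssim2^K\Big(\delta^2+\delta^{-1}\max_j\|H_j\|_{E^*}^2\Big)=2^K\delta^2+o(1).
\end{equation*}
For $\delta$ small enough and $n$ large, this contradicts \eqref{Lower}.
\end{proof}

We turn to the two analytic tools used above. The first is the quartic computation, modeled on \cite{BCP}, with $x$ in the role of time.

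\begin{lemma}\label{Quartic}
Let $\Gamma\subset\Lambda\cap(-\lambda,\lambda)$ satisfy \eqref{Hull}, let $w>0$, and let $\mu$ be the measure in \eqref{Defmu}. For $a\in\ell^2(\Gamma)$ put $u_a=\sum_ka(k)e^{i(\xi_kx+ky)}$. Then for unit vectors $a,b$,
\begin{equation*}
\int(|u_a|^2-1)(|u_b|^2-1)\,d\mu\le|\langle a,b\rangle|^2+C(R/w)^2\|a\|_\infty\|b\|_\infty.
\end{equation*}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Quartic}]
Orthogonality in $y$ gives $\int|u_a|^2d\mu=\int|u_b|^2d\mu=1$. The left-hand side is thus
\begin{equation*}
-1+\sum_{k_1-k_2+k_3-k_4=0}a(k_1)\overline{a(k_2)}\,b(k_3)\overline{b(k_4)}\,e^{-w^2Q^2/4},\qquad Q=\xi_{k_1}-\xi_{k_2}+\xi_{k_3}-\xi_{k_4}.
\end{equation*}
Write $(k_1,k_2,k_3,k_4)=(k,k+m,k+m+l,k+l)$ with $m,l\in\Z$. If $ml=0$ then $Q=0$. The terms with $m=0$ add up to $1$. Those with $l=0$ and $m\ne0$ add up to $|\langle a,b\rangle|^2-\sum|a(k)b(k)|^2$.

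On the convex hull of $\Gamma$, the function $\Xi(\kappa)=\sqrt{\lambda^2-\kappa^2}$ satisfies $-\Xi''=\lambda^2/\Xi^3\ge1/\Xi\ge1/6R$. Therefore
\begin{equation*}
|Q|=\Big|\int_0^m\!\!\int_0^l\Xi''(k+s+t)\,dtds\Big|\ge\frac{|ml|}{6R}.
\end{equation*}
For fixed $m,l$, the sum over $k$ of the moduli of the coefficients is at most $\|a\|_\infty\|b\|_\infty$, by Cauchy--Schwarz. Since $2m^2l^2\ge m^2+l^2$ when $ml\ne0$, the remaining sum of the kernel is at most
\begin{equation*}
\Big(\sum_{m\ne0}e^{-w^2m^2/288R^2}\Big)^2\lesssim(R/w)^2.\qedhere
\end{equation*}
\end{proof}

The second tool says that smallness on a measurable set survives certain Fourier multipliers.

\begin{lemma}\label{Poisson}
Let $f$ have bounded spectrum, with $\|f\|=1$ and $\|f\|_E\le\eps$, where $0<\eps\le1$. Let $0<\theta\le1$. If $\phi(\zeta)=b-\zeta\cdot v$ is nonnegative on the spectrum of $f$, then
\begin{equation}\label{Hardy1}
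\|e^{-\phi(D)}f\|_{E(v,\theta)}\le2\eps^\theta.
\end{equation}
If $b\in\Lambda$ and $\phi(\zeta)=b-k$ is nonnegative on the spectrum of $f$, then
\begin{equation}\label{Hardy2}
\int_0^\infty\|\sigma\phi(D)e^{-\sigma\phi(D)}f\|^2_{E((0,\sigma),\theta)}\frac{d\sigma}\sigma\lesssim\eps^{2\theta}\log^2(e/\eps).
\end{equation}
If $E$ is $(\gamma,L)$-thick, then $E(v,\gamma/2)$ is $(\gamma/2,L)$-thick for every $v$. Finally, if $|v_1|\le w$, then
\begin{equation}\label{BadSet}
\big|([-w,w]\times\T)\cap(E\setminus E(v,\theta))\big|\le16\pi^2\theta w.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Poisson}]
Put $\rho=\log(1/\eps)$, so that $\int e^{2\rho\one_E}|f|^2\le2$. For fixed $z$, the function $\tau\mapsto e^{i\tau\phi(D)}f(z)$ is entire, and it is bounded in the upper half-plane because $\widehat f$ is integrable and $\phi\ge0$. For real $\tau$ its modulus is $|f(z-\tau v)|$. Subharmonicity at $\tau=i$ gives $\log|e^{-\phi(D)}f|^2\le P_v\log|f|^2$. Adding $2\rho P_v\one_E$ and using Jensen's inequality, we get
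\begin{equation*}
e^{2\rho P_v\one_E}|e^{-\phi(D)}f|^2\le P_v\big(e^{2\rho\one_E}|f|^2\big).
\end{equation*}
Since $P_v$ preserves integrals over $\R\times\T$, \eqref{Hardy1} follows.

For \eqref{Hardy2}, fix $x$ and write $\tau=-y+i\sigma$. The function $F(\tau)=\sum_kf_k(x)e^{i\tau(b-k)}$ is a polynomial in $e^{i\tau}$, with
\begin{equation*}
|F(-y)|=|f(x,y)|,\qquad|F'(\tau)|=|\phi(D)e^{-\sigma\phi(D)}f(x,y)|.
\end{equation*}
The periodic harmonic function $P_{(0,\sigma)}\one_E(x,y)$ takes values in $[0,1]$ and is the real part of a power series $H$ in $e^{i\tau}$. For $p\ge0$, $G_p=e^{pH}F$ is a bounded power series in $e^{i\tau}$, and Parseval's identity gives
\begin{equation*}
\int_0^\infty\!\!\int_\T|G_p'|^2\,\sigma\,dyd\sigma\le\frac14\int_\T e^{2p\one_E}|f|^2dy.
\end{equation*}
Now $|e^{-H}|\le1$ and
\begin{equation*}
e^{\rho H}F'=(\rho+1)G_\rho'-\rho e^{-H}G'_{\rho+1}.
\end{equation*}
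Integrating also in $x$, we obtain $\iiint e^{2\rho\operatorname{Re}H}|F'|^2\sigma\,dyd\sigma dx\lesssim(\rho+1)^2$. This implies \eqref{Hardy2}.

If $E$ is $(\gamma,L)$-thick, so are its translates. Hence $P_v\one_E$ has mean at least $\gamma$ on each $[a,a+L]\times\T$. Being at most $1$, it is at least $\gamma/2$ on a proportion at least $\gamma/2$ of that set.

Lastly, let $B=E\setminus E(v,\theta)$. At each point of the segment $\{z+\tau v:0\le\tau\le1\}$ we have $P_v\one_E\ge\frac1{2\pi}\int_0^1\one_E(z+\tau v)d\tau$. Whether or not the segment meets $B$, it follows that $\int_0^1\one_B(z+\tau v)d\tau\le2\pi\theta$. Integration over $z\in[-2w,2w]\times\T$ gives \eqref{BadSet}.
\end{proof}

\section{On lines and arcs of annuli in $\R\times\Z$}

It remains to justify the reduction \eqref{Reduced} and the bound on $\beta$. We first show that a function which is small on a thick set has little mass on any single horizontal line of the annulus.

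We use Kovrijkine's form of the Logvinenko--Sereda theorem \cite{Ko}. If $S\subset\R^2$ fills a proportion at least $\gamma$ of every translate of $[0,a_1]\times[0,a_2]$, and the Fourier transform of $F\in L^2(\R^2)$ is supported in a translate of $[0,b_1]\times[0,b_2]$, then
\begin{equation*}
\|F\|_{L^2(\R^2)}\le(C/\gamma)^{C(1+a_1b_1+a_2b_2)}\|F\|_{L^2(S)},
\end{equation*}
with $C$ absolute. Apply this to $F=\psi(y)g(x,y)$, where $\psi\ne0$ is a Schwartz function with Fourier transform supported in $(-\frac12,\frac12)$. By Poisson summation, $\sum_m|\psi(y+2\pi m)|^2$ is constant. So there is $C_2\ge1$ such that
\begin{equation}\label{LS}
\|g\|\le e^{C_2\rho}\|g\|_{E'}
\end{equation}
whenever $E'\subset\R\times\T$ is $(\gamma/2,L)$-thick and $g$ has spectrum in a disc of radius $\rho\ge1$.

\begin{lemma}\label{Line}
Let $E$ be $(\gamma,L)$-thick, $W\ge1$ and $0<\eps\le1$. If $f$ has spectrum in $\A(\lambda,W)$, $\|f\|=1$ and $\|f\|_E\le\eps$, then
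\begin{equation*}
\sup_k\|f_k\|_{L^2(\R)}\le e^{C\sqrt W}\eps^{\gamma/4}.
\end{equation*}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Line}]
Fix $|k|\le\lambda$ and a sign, and let $\omega=(\pm\xi_k,k)$ and $g=e^{-q_\omega(D)/\sqrt W}f$. At the points $(\xi,k)$ of the annulus with $\pm\xi\ge0$ we have
\begin{equation*}
q_\omega=\xi_k(\xi_k-|\xi|)\le\xi_k^2-\xi^2\le W.
\end{equation*}
The corresponding part of $f_k$ thus has norm at most $e^{\sqrt W}\|g\|$.

By Lemma \ref{Poisson}, $\|g\|_{E'}\le2\eps^{\gamma/2}$ for a $(\gamma/2,L)$-thick set $E'$. By \eqref{Defq}, the part of $g$ with spectrum outside $B(\omega,\rho)$ has norm at most $e^{-\rho^2/2\sqrt W}$. Applying \eqref{LS} to the other part, we get
\begin{equation*}
\|g\|\le2e^{C_2\rho}\big(\eps^{\gamma/2}+e^{-\rho^2/2\sqrt W}\big).
\end{equation*}
Take $\rho=4C_2\sqrt W+\frac\gamma{4C_2}\log\frac1\eps$. Then $\rho^2/2\sqrt W\ge2C_2\rho$ and $e^{C_2\rho}=e^{4C_2^2\sqrt W}\eps^{-\gamma/4}$, so $\|g\|\le4e^{4C_2^2\sqrt W}\eps^{\gamma/4}$.
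\end{proof}

As in the volume bound for annuli in \cite{BCP,TaTz}, we now separate the nearly tangent lines and sort the others by the size of $\lambda-|k|$. Lemma \ref{Line} disposes of the former. The latter occupy about $\log\lambda$ scales, and \eqref{Hardy2} lets us select one of them at a cost independent of $\lambda$.

\begin{lemma}\label{Arc}
If there is a sequence satisfying \eqref{Counter}, then there is one satisfying \eqref{Reduced}.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Arc}]
Let $\eps=e^{-n\sqrt W}$. After reflections in $x$ and $y$, which may change $\alpha$ to $-\alpha$, at least a quarter of the mass of $f$ lies in $\{\xi\ge0,\,k\ge0\}$. There are at most $3nW$ lines with $0\le\lambda-k\le2nW$. By Lemma \ref{Line} their total mass is $O(nWe^{(C-n\gamma/2)\sqrt W})=o(1)$. So $f$ has mass $\gtrsim1$ in
\begin{equation}\label{Transversal}
\{\xi\ge0,\ k\ge0,\ \lambda-k>2nW\}.
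\end{equation}

\medskip

We first select a scale. Let $b$ be the element of $\Lambda\cap(\lambda,\lambda+1]$ and let $\phi=b-k$. For $N>0$ set
\begin{equation*}
\begin{gathered}
g^N=N^{-1}\phi(D)e^{-\phi(D)/N}f,\qquad E^N=E((0,1/N),\gamma/2),\\
S_N=\{\zeta\in\A(\lambda,W):\ \xi\ge0,\ k\ge0,\ N\le\lambda-k\le2N\}.
\end{gathered}
\end{equation*}
A point of the spectrum in \eqref{Transversal} belongs to $S_N$ for all $N\in[\frac12(\lambda-k),\lambda-k]$. For these $N$ we have $N\ge nW$ and $1\le\phi/N\le3$. Together with Plancherel's theorem and \eqref{Hardy2}, this gives
\begin{equation*}
\int_{nW}^\infty\|\one_{S_N}(D)g^N\|^2\frac{dN}N\gtrsim1\gtrsim\int_0^\infty\Big(\|g^N\|^2+\eps^{-\gamma/2}\|g^N\|_{E^N}^2\Big)\frac{dN}N.
\end{equation*}
Hence there is $N\ge nW$ at which the first integrand strictly exceeds a fixed positive multiple of the second. The function $g=g^N/\|g^N\|$ then satisfies
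\begin{equation*}
\|\one_{S_N}(D)g\|\gtrsim1,\qquad\|g\|_{E^N}\le\eps_1:=C\eps^{\gamma/4},
\end{equation*}
and $E^N$ is $(\gamma/2,L)$-thick.

\medskip

Next we cut the spectrum down to an arc. Since $S_N$ is not empty, $N\le\lambda$, and $R:=\sqrt{\lambda N}\ge N\ge nW$. On $S_N$ we have $\xi_k^2=(\lambda-k)(\lambda+k)\in[R^2,4R^2]$ and $0\le\xi_k-\xi\le W/R\le1$. Thus $S_N$ is covered by $O(1)$ discs $B(\omega,R/10)$ with $|\omega|=\lambda$ and $R\le\omega_1\le2R$. Choose one in which $g$ has mass $\gtrsim1$. By \eqref{Defq}, on the annulus and for large $n$,
\begin{equation*}
q_\omega\le R^2/100\ \text{ in }B(\omega,R/10),\qquad q_\omega\ge R^2/8\ \text{ outside }B(\omega,R/2).
\end{equation*}
Define $p>0$ by $e^{-p/8}=\eps_1^{\gamma/4}$, and let
\begin{equation*}
\widetilde g=\one_{B(\omega,R/2)}(D)\,e^{-pq_\omega(D)/R^2}g.
\end{equation*}
Then $\|\widetilde g\|\gtrsim e^{-p/100}$, and the sharp cutoff removes a function of norm at most $e^{-p/8}$. By Lemma \ref{Poisson}, applied to $g$ and $E^N$ with $\theta=\gamma/4$, there is a $(\gamma/4,L)$-thick set $E'$ with $\|\widetilde g\|_{E'}\le3e^{-p/8}$. After normalizing $\widetilde g$ we have
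\begin{equation*}
\|\widetilde g\|=1,\qquad\|\widetilde g\|_{E'}\le\eps_2:=C\eps_1^{\gamma/8},
\end{equation*}
and $\eps_2$ is negligible. On the spectrum of $\widetilde g$ we have $R/2\le\xi\le5R/2$, hence $0\le\xi_k-\xi\le1/\ell$, where $\ell=R/W\ge n$.

\medskip

Finally we select a position. Fix a Schwartz function $\chi$ with $\chi(0)=1$ and Fourier transform supported in $[-1,1]$, and let $h^a=\chi((x-a)/\ell)\,\widetilde g$. By Fubini's theorem,
\begin{equation*}
\int_\R\ell\sum_k|h^a_k(a)|^2\,\frac{da}\ell=\frac1{2\pi}\gtrsim\int_\R\Big(\|h^a\|^2+\eps_2^{-2}\|h^a\|_{E'}^2\Big)\frac{da}\ell.
\end{equation*}
So there is $a$ with $h^a\ne0$ and
\begin{equation*}
\|h^a\|^2+\eps_2^{-2}\|h^a\|_{E'}^2\lesssim\ell\sum_k|h^a_k(a)|^2\lesssim\|h^a\|^2.
\end{equation*}
The second inequality holds because each $h_k^a$ has spectrum in an interval of length $3/\ell$. We translate $h^a$ and $E'$ so that $a=0$, and set $h=h^a/\|h^a\|$. Then $\|h\|_{E'}\lesssim\eps_2$ and $\ell\sum|h_k(0)|^2\gtrsim1$.

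Multiplication by the cutoff moves $\xi$ by at most $1/\ell$, so it changes $|\zeta|^2$ by at most $5R/\ell+1\le6W$. The spectrum of $h$ therefore lies in
\begin{equation*}
\A\big(\sqrt{\lambda^2+6W},\,13W\big)\cap\{R/3\le\xi\le3R\}
\end{equation*}
and has diameter at most $2R$. Replacing $(\lambda,W,E)$ by $(\sqrt{\lambda^2+6W},13W,E')$ divides $\ell$ by $13$ and does not change which quantities are negligible. This gives \eqref{Reduced}.
\end{proof}

\end{document}
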